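\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\title[Eigenfunctions and Schrödinger waves on small sets]{On the size of toral eigenfunctions and Schrödinger waves on sets of small measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
How small can a normalized eigenfunction, or a free Schrödinger wave, be on a subset of measure $\mu$ of a torus? We prove that its mass there is at least $\exp(-C\mu^{-1}\log(2/\mu))$, for every measurable set, for eigenfunctions of any flat two-torus and for waves on the circle. The same holds for waves on the two-torus and products of a time interval with a measurable set. In every dimension, the bound is $\exp(-C\mu^{-1}\log(1/\rho))$ for arbitrary unions of balls of radius $\rho$. For waves the power $\mu^{-1}$ is optimal, whereas Nazarov's theorem on lacunary series gives $\mu^{-2-\epsilon}$. The proof combines Jensen's inequality along rays with orthogonality. We give applications to quantum limits and to control, and we disprove a conjecture of Germain, Moyano and Zhu in dimensions four and five.
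\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Eigenfunctions and Schrödinger waves on tori}

Let $\T^d=\R^d/(2\pi\Z)^d$. The spectrum (that is, the Fourier support) of a solution of $-\Delta u=\lambda^2u$ on $\T^d$ lies on the sphere of radius $\lambda$. We write $\mathcal N_d(\lambda)$ for the number of integer points on this sphere. By a \emph{wave} we mean a function
\[
u(t,x)=e^{it\Delta}u_0(x)=\sum_{k\in\Z^d}c_ke^{i(k\cdot x-|k|^2t)},\qquad u_0\in L^2(\T^d).
\]
It is defined on $\T^{1+d}$, and its spectrum lies on the paraboloid
\[
\mathcal P_d=\{(-|k|^2,k):k\in\Z^d\}.
\]
Every torus is equipped with its Haar measure of total mass one, denoted by $|\cdot|$.

\subsection{Observability from small sets}

We look for inequalities
\begin{equation}\label{eq:obs}
\int_E|u|^2\ge m\,\|u\|_{L^2}^2,
\end{equation}
valid for all eigenfunctions or all waves, in which $m>0$ is explicit and does not depend on the frequency. Germain, Moyano and Zhu \cite{GMZ} studied this problem for eigenfunctions when $E$ is a ball. Here $E$ is a general set, and the question is how $m$ depends on $|E|$.

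\subsection{Known results}

\begin{itemize}
\item \emph{Bounds depending on the frequency.} For eigenfunctions and any measurable set, \eqref{eq:obs} holds with $m=(c|E|)^{C\lambda}$. This follows from the Turán--Nazarov inequality \cite{Nazarov,FM} or from the Remez inequality of Logunov and Malinnikova \cite{LM}.

\item \emph{Uniform bounds without a rate.} Some $m=m(E)>0$ exists in the following cases: eigenfunctions and open sets (Connes \cite{Connes}); eigenfunctions on $\T^2$ and measurable sets (Zygmund \cite{Zyg72}); waves on $\T^{1+2}$ and sets $(0,T)\times\omega$ with $\omega$ measurable (Burq and Zworski \cite{BZw}); waves on $\T^{1+1}$ and all measurable sets (Burq and Zhu \cite{BZh}). See also \cite{BGSZ}.

\item \emph{Uniform bounds with a rate, for open sets.} For a ball of radius $r$ and $d\ge4$, the bound of \cite{GMZ} is $m\gtrsim\exp(-Cr^{-h(d)-\epsilon})$ when $r>\lambda^{-\delta(d)}$. Here $h(4)=6$, and $h(d)$ grows factorially. Quantitative estimates for waves and open sets are studied by Le Balc'h and Yu \cite{LY}.

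\item \emph{Uniform bounds with a rate, for measurable sets.} The closest result to ours is due to Nazarov \cite[Ch.~3]{Nazarov}. For a set of frequencies $A$, let
\[
R(A)=\max\Bigl(1,\ \sup_{p\ne0}\#\{(k,k')\in A^2:k-k'=p\}\Bigr).
\]
If $A\subset\Z$ and $R=R(A)<\infty$, he proved \eqref{eq:obs} for functions with spectrum in $A$, with
\begin{equation}\label{eq:naz}
m=\exp\bigl(-C_{\epsilon,R}\,|E|^{-2-\epsilon}\bigr).
\end{equation}
By restriction to closed geodesics, this carries over to eigenfunctions on $\T^2$ and to waves on $\T^{1+1}$.
\end{itemize}

\subsection{Notations}

The letters $C,c$ stand for positive constants that may change from line to line. They are absolute unless a dependence is indicated by a subscript or stated in the text. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. The norm and inner product are those of $L^2$. The open ball of radius $r$ about the origin is $B_r$, and $B(\xi,r)$ is the closed ball about $\xi$. We set
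\[
\Theta(\mu)=\frac1\mu\log\frac2\mu\qquad(0<\mu\le1).
\]
We use the standard fact (see \cite[\S1.3]{Hor}) that there is a smooth function $\varphi\ge0$ on $\R^n$, supported in $B_1$, with
\begin{equation}\label{eq:bump}
\int\varphi=1,\qquad\Bigl|\int\varphi(x)e^{-ix\cdot\xi}\dd x\Bigr|\le C_ne^{-c_n|\xi|^{1/2}}.
\end{equation}

\section{Results and perspectives}

\subsection{Main results and organization of the article}

Our main inequality is proved in \S\ref{sec:rays} and \S\ref{sec:main}. For spectra on spheres and paraboloids, it replaces the exponent $2+\epsilon$ in \eqref{eq:naz} by $1$, up to a logarithm. Its dependence on $R(A)$ is only polynomial.

\begin{thm}[Turán--Nazarov inequality on spheres and paraboloids]\label{thm:main}
Let $A$ be a finite set of frequencies of a flat torus $\T$. Assume that $A$ lies on a sphere in an affine subspace of dimension $d$, or that $\T=\T^{1+d}$ and $A\subset\mathcal P_d$. Then, for every $u$ with spectrum in $A$ and every measurable $E\subset\T$ with $|E|>0$,
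\[
\int_E|u|^2\ge\exp\Bigl(-\frac{C_d}{|E|}\log\frac{2R(A)}{|E|}\Bigr)\|u\|^2 .
\]
\end{thm}

In particular, for eigenfunctions on $\T^d$ and any measurable set, the bound $(c|E|)^{C\lambda}$ can be replaced by $(|E|/2\lambda)^{C_d/|E|}$ when $\lambda\ge1$. In \S\ref{sec:uniform} we deduce two theorems in which the frequency has disappeared.

\begin{thm}[Measurable sets]\label{thm:low}
There is an absolute constant $C$ such that
\[
\int_E|u|^2\ge e^{-C\Theta(|E|)}\|u\|^2
\]
in each of the following cases, provided that $|E|>0$.
\begin{enumerate}[label=(\roman*)]
\item $u$ is an eigenfunction on any flat torus of dimension two, and $E$ is measurable.
\item $u$ is a wave on $\T^{1+1}$, and $E\subset\T^{1+1}$ is measurable.
\item $u$ is a wave on $\T^{1+2}$, and $E=(0,T)\times\omega$ with $0<T\le2\pi$ and $\omega\subset\T^2$ measurable.
\end{enumerate}
\end{thm}

Taking for $E$ a sublevel set, we obtain in cases (i) and (ii), for $\|u\|=1$,
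\[
\bigl|\{|u|\le e^{-h}\}\bigr|\lesssim\frac{\log h}{h}\qquad(h\ge2).
\]
Thus $\int|\log|u||^p\le C_p$ for all $p<1$, whereas \eqref{eq:naz} gives this for $p<1/2$.

\begin{thm}[All dimensions]\label{thm:high}
Let $u$ be an eigenfunction on $\T^d$ or a wave on $\T^{1+d}$. Let $E$ be any nonempty union of open balls of radius $\rho\le1/2$ in the corresponding torus. Then
\[
\int_E|u|^2\ge\exp\Bigl(-\frac{C_d}{|E|}\log\frac1\rho\Bigr)\|u\|^2 .
\]
\end{thm}

The number and the positions of the balls are arbitrary. The classical Gaussian example, recalled in \S\ref{sec:examples}, shows that for waves both theorems are optimal up to the logarithm.

\begin{prop}[Optimality]\label{prop:opt}
For $d\ge1$ and $0<T\le1$, let $E=(0,T)\times(\frac\pi2,\frac{3\pi}2)\times\T^{d-1}$, so that $|E|\sim T$. There is a wave $u\neq0$ with
\[
\int_E|u|^2\le Ce^{-c/|E|}\|u\|^2 .
\]
Moreover, $E$ contains a union of balls of radius $T/2$ whose measure is $\sim T$.
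\end{prop}

The proof of Theorem~\ref{thm:main} goes as follows. A sphere or paraboloid lies on one side of its tangent plane at any point $\xi$. Along the rays of direction normal to this plane, $u$ is therefore, up to a phase, the boundary value of a bounded holomorphic function on a half-plane. Inside the half-plane one finds the Gaussian localizations of $u$ near the frequency $\xi$. Jensen's inequality transfers the smallness of $u$ to these localizations, and the price of isolating a piece of mass $\delta$ is only $\log(1/\delta)$. We can thus afford a large number of almost orthogonal pieces, and these cannot all be small on the same set.

Some of the ingredients are classical. The bound for the Mahler measure of a polynomial by its extreme coefficients goes back to \cite{Mahler}; see also \cite{PR}. Jensen's inequality was applied to toral eigenfunctions by Bourgain and Rudnick \cite{BR}. The orthogonality argument of \S\ref{sec:orth} is Zygmund's \cite{Zyg74}, and it also underlies \eqref{eq:naz}. The passage to clusters in \S\ref{sec:clusters} follows \cite{Connes,GMZ}.

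\subsection{Application to quantum limits}

A quantum limit on $\T^d$ is a weak limit of measures $|u_j|^2\dd x$, where the $u_j$ are normalized eigenfunctions whose eigenvalues tend to infinity. As in \cite{GMZ}, let $m_d(r)$ be the infimum of $\mathfrak m(B_r)/|B_r|$ over all quantum limits $\mathfrak m$.

\begin{cor}\label{cor:ql}
\begin{enumerate}[label=(\roman*)]
\item Every quantum limit $\mathfrak m$ on $\T^3$ satisfies $\mathfrak m(E)\ge e^{-C\Theta(|E|)}$ for every Borel set $E$ with $|E|>0$.
\item For $d\ge2$ and $r\le1/2$, we have $m_d(r)\ge\exp(-C_dr^{1-d}\log(1/r))$.
\end{enumerate}
\end{cor}

Part (ii) replaces the factorial exponent $h(d)$ by $d-1$. Conjecture~2 of \cite{GMZ} predicts that $m_d(r)\gtrsim\exp(-C_dr^{3-d})$ for all $d\ge4$. We show in \S\ref{sec:examples} that this fails in the first two cases.

\begin{prop}\label{prop:conj}
If $d=4$ or $d=5$, then $\limsup_{r\to0}r^{d-3}\log(1/m_d(r))=\infty$.
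\end{prop}

\subsection{Application to control theory}

By the Hilbert uniqueness method \cite{Lions}, Theorem~\ref{thm:low} bounds the cost of controls. Let $E\subset(0,2\pi)\times\T^d$ be as in case (ii) or (iii), and let $u_0\in L^2(\T^d)$. Then there is a function $f$ vanishing outside $E$, with
\[
\|f\|\le e^{C\Theta(|E|)}\|u_0\|,
\]
such that the solution of $i\partial_tu+\Delta u=f$, $u(0)=u_0$, vanishes at time $2\pi$ (at time $T$ in case (iii)). This makes the results of \cite{BZw,BZh} for the free equation quantitative. For a fixed measurable $\omega\subset\T^2$, the cost of controlling from $\omega$ in a short time $T$ is at most $\exp(C_\omega T^{-1}\log(1/T))$.

\subsection{Open questions}

The results above leave three things unproved.

First, we do not know whether the logarithm in Theorem~\ref{thm:low} can be removed.

Second, we do not obtain a frequency-independent bound for arbitrary measurable sets when the torus carrying $u$ has dimension three or more. There $R(A)$ is unbounded. We expect that Theorem~\ref{thm:high} remains true with $\log(2/|E|)$ in place of $\log(1/\rho)$.

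Third, Proposition~\ref{prop:opt} concerns waves only. For eigenfunctions the exponent is probably not optimal, and we do not reach the exponent $d-3$ predicted in \cite{GMZ}. Proposition~\ref{prop:conj} does not contradict that prediction at the level of exponents.

\section{Examples and upper bounds}\label{sec:examples}

\subsection{A Gaussian wave}

\begin{proof}[Proof of Proposition~\ref{prop:opt}]
By Poisson summation,
\[
u(t,x)=\sum_{k\in\Z}e^{-Tk^2}e^{i(kx_1-k^2t)}
=\sqrt{\frac{\pi}{T+it}}\ \sum_{j\in\Z}\exp\Bigl(-\frac{(x_1-2\pi j)^2}{4(T+it)}\Bigr).
\]
For $0<t<T$, the real part of $(T+it)^{-1}$ is at least $(2T)^{-1}$. Hence $|u|\lesssim T^{-1/2}e^{-\pi^2/(32T)}$ on $E$, while $\|u\|\ge1$. For the last assertion, take the balls of radius $T/2$ centered on $\{T/2\}\times[\frac{3\pi}4,\frac{5\pi}4]\times\T^{d-1}$.
\end{proof}

\subsection{Spheres with many integer points}

The next proof applies the construction of \cite[\S4--5]{GMZ} to spheres that are unusually rich in integer points.

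\begin{proof}[Proof of Proposition~\ref{prop:conj}]
Let $n=d-1$. Put $b=-1$ if $n=3$, and $b=0$ if $n=4$. For an odd prime $p$, the congruence $|k|^2\equiv b\pmod p$ has $p^2+p$ solutions if $n=3$, and $p^3+p^2-p$ solutions if $n=4$ \cite[Thms.~6.26, 6.27]{LN}. Both numbers are at least $p^{n-1}(1+\frac1{2p})$.

Let $Q$ be a product of distinct odd primes, and let $X\to\infty$. The number of $k\in\Z^n$ with $X<|k|^2\le2X$ and $|k|^2\equiv b\pmod Q$ is then
\[
\gtrsim X^{n/2}Q^{-1}\prod_{p\mid Q}\Bigl(1+\frac1{2p}\Bigr).
\]
These points lie on $O(X/Q)$ spheres, and the product can be made arbitrarily large. So for each fixed $K$ there are arbitrarily large $\lambda$ with $\mathcal N_n(\lambda)\ge M:=\lceil K\lambda^{n-2}\rceil$.

Let $N$ be the largest integer with $2N^{n-1}<M$. The restrictions to the sphere of the polynomials of degree less than $N$ form a space of dimension at most $2N^{n-1}$. Hence there is a normalized eigenfunction $f$ on $\T^n$, with at most $M$ frequencies, whose derivatives of order less than $N$ vanish at the origin. By Taylor's formula,
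\[
|f(x)|\le M^{1/2}\frac{(\lambda|x|)^N}{N!}\le M^{1/2}e^{-N}\qquad\text{for }|x|\le r:=\frac{N}{e^2\lambda}.
\]
The functions $e^{ijx_d}f(x_1,\dots,x_n)$, $j\in\Z$, are eigenfunctions on $\T^d$, so $|f|^2\dd x$ is a quantum limit. For large $\lambda$ this gives $\log(1/m_d(r))\ge N$. Finally $r\to0$ as $\lambda\to\infty$, and $r^{d-3}N\sim N^{n-1}\lambda^{2-n}\sim K$. Since $K$ is arbitrary, the proof is complete.
\end{proof}

\section{Propagation of smallness along rays}\label{sec:rays}

In this section and the next, $\T$ and $A$ are as in Theorem~\ref{thm:main}, and $x$ denotes the variable on $\T$, including time in the case of waves. We fix $h>0$ and
\[
u=\sum_{k\in A}c_ke^{ik\cdot x},\qquad\|u\|=1,\qquad E=\{|u|\le e^{-h}\},\qquad\mu=|E|.
\]

\subsection{Gaussian localizations}

To each $k\in A$ we attach a point $\bar k\in\R^d$. On a sphere, $\bar k$ is $k$ written in orthonormal coordinates of the affine subspace. On the paraboloid, $\bar k$ is the spatial component of $k$. The map $k\mapsto\bar k$ is injective. For each $\xi\in A$ there is a vector $v_\xi$ with
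\begin{equation}\label{eq:affine}
|\bar k-\bar\xi|^2=v_\xi\cdot(k-\xi)\qquad\text{for all }k\in A.
\end{equation}
Indeed, take $v_\xi=2(z-\xi)$ for a sphere of center $z$, and $v_\xi=(-1,-2\bar\xi)$ for the paraboloid. For $a>0$ we define
\[
u_{\xi,a}(x)=\sum_{k\in A}c_ke^{-a|\bar k-\bar\xi|^2}e^{ik\cdot x},\qquad
P_{\xi,a}f(x)=\frac1\pi\int_\R\frac{a}{a^2+s^2}\,f(x+sv_\xi)\dd s .
\]
The operator $P_{\xi,a}$ is positive and self-adjoint, and it preserves integrals over $\T$.

\begin{lem}\label{lem:jensen}
For $\xi\in A$ and $a>0$, we have everywhere on $\T$
\[
\log|u_{\xi,a}|\le P_{\xi,a}\log|u|,\qquad|u_{\xi,a}|^2\le P_{\xi,a/2}|u_{\xi,a/2}|^2 .
\]
\end{lem}

\begin{proof}
Fix $x$. The entire function
\[
F(z)=\sum_{k\in A}c_ke^{ik\cdot x}e^{iz|\bar k-\bar\xi|^2}
\]
is bounded in the upper half-plane. By \eqref{eq:affine}, $|F(s)|=|u(x+sv_\xi)|$ and $|F(s+ib)|=|u_{\xi,b}(x+sv_\xi)|$ for $s\in\R$ and $b>0$. The functions $\log|F|$ and $|F|^2$ are subharmonic and bounded above, so they are majorized by their Poisson integrals. Apply this at the point $ia$: to $\log|F|$ in the half-plane $\operatorname{Im}z>0$, and to $|F|^2$ in the half-plane $\operatorname{Im}z>a/2$.
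\end{proof}

\begin{lem}\label{lem:small}
For $\xi\in A$, $a>0$ and $\theta>0$,
\begin{equation}\label{eq:dense}
\int_{\{P_{\xi,a}\one_E\ge\theta\}}|u_{\xi,a}|^2\le2e^{-2\theta h}.
\end{equation}
Moreover, if $c_\xi\ne0$, then
\begin{equation}\label{eq:vertex}
\mu h\le\log\frac1{|c_\xi|}+\frac12 .
\end{equation}
\end{lem}

\begin{proof}
We have $\log|u|\le-h\one_E+\frac12\log(1+|u|^2)$. By Lemma~\ref{lem:jensen} and the concavity of the logarithm,
\[
|u_{\xi,a}|^2\le\exp(-2hP_{\xi,a}\one_E)\,P_{\xi,a}(1+|u|^2).
\]
Integration gives \eqref{eq:dense}. Integrating the first inequality of Lemma~\ref{lem:jensen} gives
\[
\int\log|u_{\xi,a}|\le\int\log|u|\le-\mu h+\frac12 .
\]
As $a\to\infty$, $|u_{\xi,a}|$ converges uniformly to $|c_\xi|$, which yields \eqref{eq:vertex}.
\end{proof}

\subsection{Points where the set is sparse along the ray}

Estimate \eqref{eq:dense} says nothing about the set
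\[
Z_{\xi,a}=\{x\in E:P_{\xi,a}\one_E(x)<\theta\}.
\]
We control this set in two ways. The first applies to many scales and one direction. The second applies to one scale, and it bounds the mass of $u_{\xi,a}$ rather than the measure.

\begin{lem}\label{lem:sparse}
Let $\xi\in A$ and $\theta>0$.
\begin{enumerate}[label=(\roman*)]
\item For every finite set $\mathcal A\subset(0,\infty)$, the union of the sets $Z_{\xi,a}$, $a\in\mathcal A$, has measure at most $2\pi\theta$.
\item For every $a>0$,
\[
\int_E|u_{\xi,a}|^2\le2e^{-2\theta h}+C\theta\|u_{\xi,a/2}\|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Fix $x$. For a subset $Y$ of $\T$, write $Y^x=\{s\in\R:x+sv_\xi\in Y\}$. The Poisson kernel is at least $(2\pi a)^{-1}$ on $[-a,a]$. Hence
\begin{equation}\label{eq:interval}
s\in Z_{\xi,a}^x\quad\Longrightarrow\quad\bigl|E^x\cap[s-a,s+a]\bigr|\le2\pi a\theta,
\end{equation}
where on $\R$ we use Lebesgue measure.

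(i) Call the union $Z$. A compact subset of $Z^x\cap[-S,S]$ is covered by finitely many of the open intervals $(s-a,s+a)$ from \eqref{eq:interval}. After discarding redundant intervals, no point lies in more than two of them. Since $Z\subset E$, we obtain
\[
|Z^x\cap[-S,S]|\le2\pi\theta(2S+2\max\mathcal A).
\]
Integrate in $x$, divide by $2S$, and let $S\to\infty$.

(ii) Let $Z=Z_{\xi,a}$. By \eqref{eq:interval}, $Z^x$ has measure at most $2\pi a\theta$ in every interval of length $a$. Summing over the intervals $[ja,(j+1)a]$, $j\in\Z$, gives $P_{\xi,a/2}\one_Z\le C\theta$ everywhere. By Lemma~\ref{lem:jensen} and self-adjointness,
\[
\int_Z|u_{\xi,a}|^2\le\int|u_{\xi,a/2}|^2\,P_{\xi,a/2}\one_Z\le C\theta\|u_{\xi,a/2}\|^2 .
\]
On $E\setminus Z$ we use \eqref{eq:dense}.
\end{proof}

\section{Lower bounds: the main inequality}\label{sec:main}

\subsection{Almost orthogonal families}\label{sec:orth}

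Let $R=R(A)$.

\begin{lem}\label{lem:orth}
Let $w_1,\dots,w_J$ have spectrum in $A$ and norm one. Assume that $|\langle w_i,w_j\rangle|\le J^{-1/2}$ for $i\ne j$. Then, for every measurable set $F$,
\[
\frac1J\sum_{j=1}^J\int_F|w_j|^2\ge|F|-\Bigl(\frac{2R|F|}{J}\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
Put $g=J^{-1}\sum_j|w_j|^2$ and $\gamma_{kk'}=J^{-1}\sum_j\widehat w_j(k)\overline{\widehat w_j(k')}$. The mean of $g$ is one. Each of its other Fourier coefficients is a sum of at most $R$ of the numbers $\gamma_{kk'}$. Therefore
\[
\|g-1\|^2\le R\sum_{k,k'}|\gamma_{kk'}|^2=\frac R{J^2}\sum_{i,j}|\langle w_i,w_j\rangle|^2\le\frac{2R}J .
\]
Conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Atoms, balls and annuli}

To apply Lemma~\ref{lem:orth}, we need many localizations of $u$ whose mass is not too small. The distribution of the frequencies may have structure at any number of scales. The next lemma shows that three configurations cover all possibilities.

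\begin{lem}\label{lem:three}
For each $d$ there is $\delta_d>0$ with the following property. Let $\nu$ be a finitely supported probability measure on $\R^d$. Let $J\ge1$ be an integer, $\delta=\delta_dJ^{-3}$ and $L=\log(1/\delta)$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $\nu$ has an atom of mass at least $\delta$.
\item There are $\zeta_1,\dots,\zeta_J\in\supp\nu$ and radii $r_j>0$ such that the balls $B(\zeta_j,Lr_j)$ are pairwise disjoint, and
\[
\nu(B(\zeta_j,r_j))\ge\delta,\qquad\nu(B(\zeta_j,sr_j))\le C_ds^d\delta\quad(1\le s\le L).
\]
\item There are $\zeta\in\supp\nu$ and radii $0<r_j\le r_j'$, $1\le j\le J$, such that $r_{j+1}=r_j'/\delta$ for $j<J$, and
\[
\nu\{y:r_j\le|y-\zeta|\le r_j'\}\ge\delta\qquad(1\le j\le J).
\]
\end{enumerate}
Any sufficiently small $\delta_d$ is admissible.
\end{lem}

\begin{proof}
Assume that (a) fails. For $y\in\supp\nu$, let $r(y)>0$ be the least radius such that $\nu(B(y,r(y)))\ge\delta$. We shall use the following covering bound. If $S\subset\supp\nu$ lies in a ball of radius $s\varrho$ with $s\ge1$, and if $r\ge\varrho$ on $S$, then
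\begin{equation}\label{eq:cover}
\nu(S)\le C_ds^d\delta .
\end{equation}
Indeed, $S$ is covered by $C_ds^d$ balls of radius $\varrho/2$ centered in $S$, and each has mass less than $\delta$.

For $\zeta\in\supp\nu$, put
\[
S(\zeta)=\{y\in\supp\nu:|y-\zeta|\le2Lr(y)\}.
\]
Choose $\zeta_1,\zeta_2,\dots$ successively. The point $\zeta_j$ minimizes $r$ on $\supp\nu\setminus\bigcup_{i<j}S(\zeta_i)$, as long as this set is nonempty.

\emph{Suppose that $J$ points can be chosen.} The radii $r_j=r(\zeta_j)$ are nondecreasing, and
\begin{equation}\label{eq:apart}
|\zeta_i-\zeta_j|>2Lr_j\qquad(i<j).
\end{equation}
So the balls $B(\zeta_j,Lr_j)$ are disjoint. Suppose that some $y\in\supp\nu\cap B(\zeta_j,Lr_j)$ had $r(y)<r_j/2$. By the choice of $\zeta_j$, it would lie in $S(\zeta_i)$ for some $i<j$. Then $|\zeta_i-\zeta_j|\le2Lr(y)+Lr_j<2Lr_j$, contradicting \eqref{eq:apart}. Hence $r\ge r_j/2$ on $\supp\nu\cap B(\zeta_j,Lr_j)$, and \eqref{eq:cover} gives (b).

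\emph{Suppose that the selection stops earlier.} Then $S=S(\zeta)$ has mass at least $1/J$ for some $\zeta\in\supp\nu$. On the part of $S$ in the shell $\varrho\le|y-\zeta|\le2\varrho$, we have $r\ge\varrho/(2L)$. By \eqref{eq:cover}, this part has mass at most $C_dL^d\delta$. Summing over $O(L)$ dyadic shells,
\begin{equation}\label{eq:shell}
\nu\bigl(S\cap\{\varrho\le|y-\zeta|\le\varrho/\delta\}\bigr)\le C_dL^{d+1}\delta\qquad(\varrho>0).
\end{equation}
Let $r_1$ be the least positive distance from $\zeta$ to a point of $\supp\nu$. Given $r_j$, let $r_j'$ be the least radius for which $S\cap\{r_j\le|y-\zeta|\le r_j'\}$ has mass at least $\delta$, and put $r_{j+1}=r_j'/\delta$. By \eqref{eq:shell}, the part of $S$ in $\{r_j\le|y-\zeta|<r_{j+1}\}$ has mass at most $C_dL^{d+1}\delta$. The atom at $\zeta$ has mass less than $\delta$. So the construction can be carried out $J$ times, provided that $C_dJL^{d+1}\delta<1/J$. This holds if $\delta_d$ is small, because
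\[
J^2L^{d+1}\delta=\delta_d^{2/3}\,\delta^{1/3}L^{d+1}\le C_d\,\delta_d^{2/3}.
\]
This proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Constants may now depend on $d$. We keep the notation of \S\ref{sec:rays} and assume $\mu>0$. We claim that
\begin{equation}\label{eq:goal}
h\le\frac C\mu\log\frac{2R}\mu .
\end{equation}
Let $\nu=\sum_k|c_k|^2\delta_{\bar k}$, where $\delta_{\bar k}$ is the Dirac mass at $\bar k$. Apply Lemma~\ref{lem:three} with
\[
J=\lceil32R/\mu\rceil .
\]
Then $L=\log(1/\delta)\lesssim\log(2R/\mu)$. We take $\delta_d$ so small that $L\ge2$ and $32\delta\le J^{-1/2}$. For $F\subset E$, the error term in Lemma~\ref{lem:orth} is at most $\mu/4$. Finally, let $\theta=c_0\mu$, where $c_0$ is a small constant.

\smallskip
\emph{Case (a).} Some coefficient satisfies $|c_\xi|^2\ge\delta$, and \eqref{eq:goal} follows from \eqref{eq:vertex}.

\smallskip
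\emph{Case (b).} Write $\zeta_j=\bar\xi_j$ with $\xi_j\in A$. Put $a_j=r_j^{-2}$ and $w_j=u_{\xi_j,a_j}$. The bounds in (b) give
\[
\|w_j\|^2\ge e^{-2}\delta,\qquad
\|u_{\xi_j,a_j/2}\|^2=\int e^{-|y-\zeta_j|^2/r_j^2}\dd\nu(y)\le C\delta+e^{-L^2}\le C\delta .
\]
For $i\ne j$, every point lies outside one of the balls $B(\zeta_i,Lr_i)$ and $B(\zeta_j,Lr_j)$. Hence $|\langle w_i,w_j\rangle|\le e^{-L^2}\le\delta^2$, and the functions $w_j/\|w_j\|$ satisfy the hypothesis of Lemma~\ref{lem:orth}. That lemma with $F=E$, followed by Lemma~\ref{lem:sparse}(ii), gives
\[
\frac{3\mu}4\le\frac1J\sum_j\frac1{\|w_j\|^2}\int_E|w_j|^2\le C\delta^{-1}e^{-2\theta h}+C\theta .
\]
If $c_0$ is small, the last term is at most $\mu/4$. Then $e^{-2\theta h}\gtrsim\mu\delta$, which implies \eqref{eq:goal}.

\smallskip
\emph{Case (c).} Write $\zeta=\bar\xi$ with $\xi\in A$, and put
\[
a_j=(2r_j')^{-2},\qquad b_j=2r_j^{-2},\qquad w_j=u_{\xi,a_j}-u_{\xi,b_j}.
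\]
The Fourier coefficients of $w_j$ are $f_j(\ell)c_k$, where $\ell=|\bar k-\zeta|^2$ and
\[
f_j(\ell)=e^{-a_j\ell}-e^{-b_j\ell},\qquad0\le f_j(\ell)\le\min(e^{-a_j\ell},b_j\ell).
\]
On the $j$-th annulus, $f_j\ge e^{-1/4}-e^{-2}>1/2$. So $\|w_j\|^2\ge\delta/4$. For $i<j$,
\[
f_i(\ell)f_j(\ell)\le b_j\ell e^{-a_i\ell}\le\frac{b_j}{a_i}=8\Bigl(\frac{r_i'}{r_j}\Bigr)^2\le8\delta^2 .
\]
Hence $|\langle w_i,w_j\rangle|\le8\delta^2$, and the functions $w_j/\|w_j\|$ again satisfy the hypothesis of Lemma~\ref{lem:orth}.

All these functions come from the same direction $v_\xi$. Let $F$ be obtained from $E$ by removing the sets $Z_{\xi,a_j}$ and $Z_{\xi,b_j}$ for all $j$. If $c_0\le1/(4\pi)$, then $|F|\ge\mu/2$ by Lemma~\ref{lem:sparse}(i). By \eqref{eq:dense}, $\int_F|w_j|^2\le8e^{-2\theta h}$. Lemma~\ref{lem:orth} now gives
\[
\frac\mu4\le32\,\delta^{-1}e^{-2\theta h},
\]
and \eqref{eq:goal} follows.

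\smallskip
It remains to deduce the theorem. Let $E'$ be any measurable set with $\mu'=|E'|>0$, and choose
\[
h=\frac{4C}{\mu'}\log\frac{4R}{\mu'},
\]
where $C$ is the constant in \eqref{eq:goal}. The right side of \eqref{eq:goal} is decreasing in $\mu$, so the set $\{|u|\le e^{-h}\}$ has measure less than $\mu'/2$. Therefore $\int_{E'}|u|^2\ge\frac12\mu'e^{-2h}$, which is the stated bound.\qed

\section{Lower bounds independent of the frequency}\label{sec:uniform}

By density, it suffices to treat waves with finite spectrum. We normalize $\|u\|=1$ and write $\mu=|E|$.

\subsection{Measurable sets}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
A circle meets a nontrivial translate of itself in at most two points, so $R(A)\le2$ in case (i). In case (ii), two distinct integers $k,k'$ are determined by $k-k'$ and $k^2-k'^2$, so $R(A)=1$. Both cases follow from Theorem~\ref{thm:main}.

In case (iii) we first localize the energy. Write $u=\sum_ne^{-int}f_n(x)$, where $-\Delta f_n=nf_n$. Take $\varphi$ from \eqref{eq:bump} in one variable, and put
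\[
\psi(s)=\frac4T\varphi\Bigl(\frac{4s}T\Bigr),\qquad\widehat\psi(\tau)=\int\psi(s)e^{-is\tau}\dd s,\qquad\kappa=\sum_{j\in\Z}|\widehat\psi(j)|^2=2\pi\int\psi^2\ge1 .
\]
For $j\in\Z$, define
\[
U_j(t,x)=\int\psi(s)e^{ijs}u(t+s,x)\dd s=\sum_n\widehat\psi(n-j)e^{-int}f_n(x).
\]
Parseval's identity in $s$ gives $\sum_j|U_j(t,x)|^2=2\pi\int\psi(s)^2|u(t+s,x)|^2\dd s$. With $E'=(T/4,3T/4)\times\omega$, it follows that
\begin{equation}\label{eq:energy}
\sum_j\int_{E'}|U_j|^2\le\kappa\int_E|u|^2 .
\end{equation}

Let $W\ge2$ be an integer, and let $V_j$ be the part of $U_j$ with $|n-j|\le W$. Then
\[
\sum_j\|V_j\|^2=\kappa-\epsilon,\qquad
\sum_j\|U_j-V_j\|^2=\epsilon:=\sum_{|j|>W}|\widehat\psi(j)|^2\le CT^{-1}e^{-c(TW)^{1/2}}.
\]
Prescribing $k-k'\ne0$ and $|k|^2-|k'|^2$ confines $k\in\Z^2$ to a line, and a line meets each circle in at most two points. So the spectrum of $V_j$ satisfies $R\le4W+2$. By Theorem~\ref{thm:main},
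\[
\int_{E'}|V_j|^2\ge\eta\|V_j\|^2,\qquad\eta=\exp\Bigl(-\frac C\mu\log\frac W\mu\Bigr).
\]
Take $W=\lceil(2/\mu)^K\rceil$. Since $T\ge\mu$, we have $\epsilon\le\eta/8$ if $K$ is a large enough absolute constant. Now $|U_j|^2\ge\frac12|V_j|^2-|U_j-V_j|^2$, so \eqref{eq:energy} yields
\[
\kappa\int_E|u|^2\ge\frac\eta2(\kappa-\epsilon)-\epsilon\ge\frac{\eta\kappa}4 .
\]
This is the required bound.
\end{proof}

\subsection{Unions of balls}\label{sec:clusters}

Let $D\ge2$. Join two points of the spectrum of $u$ when their distance is at most $D$, and call the connected components \emph{$D$-clusters}. Let $u=\sum_\alpha u_\alpha$ be the corresponding orthogonal decomposition. For a smooth real function $\chi$, the Cauchy--Schwarz inequality bounds the cross terms and gives
\begin{equation}\label{eq:split}
\int\chi|u|^2\ge\sum_\alpha\int\chi|u_\alpha|^2-\sum_{|p|>D}|\widehat\chi(p)| .
\end{equation}

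\begin{proof}[Proof of Theorem~\ref{thm:high}]
Constants depend on $d$. Let $n$ be the dimension of the torus, and write $E=F+B_\rho$ and $E'=F+B_{\rho/2}$. A maximal $\rho$-separated subset of $F$ shows that $|E'|\ge4^{-n}\mu$. Also $\mu\gtrsim\rho^n$.

Let $\chi$ be the convolution of the indicator of $F+B_{3\rho/4}$ with the function \eqref{eq:bump}, rescaled to be supported in $B_{\rho/4}$ with integral one. Then
\[
\one_{E'}\le\chi\le\one_E,\qquad\sum_{|p|>D}|\widehat\chi(p)|\le C\rho^{-n}e^{-c(\rho D)^{1/2}}.
\]
Take $D=\rho^{-K}$ with $K\ge1$. By Lemma~\ref{lem:cluster}, each $D$-cluster has at most $D^C$ points, and hence $R\le D^C$. Theorem~\ref{thm:main} and \eqref{eq:split} give
\[
\int_E|u|^2\ge\exp\Bigl(-\frac{CK}\mu\log\frac1\rho\Bigr)-C\rho^{-n}\exp\bigl(-c\rho^{-(K-1)/2}\bigr),
\]
with constants independent of $K$. Since $\mu\gtrsim\rho^n$ and $\rho\le1/2$, the second term is at most half of the first when $K=K(d)$ is large.
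\end{proof}

\subsection{Quantum limits}

\begin{proof}[Proof of Corollary~\ref{cor:ql}]
Let $|u_j|^2\dd x\rightharpoonup\mathfrak m$. Let $Y$ be a compact subset of an open set $U\subset\T^d$. Suppose that
\[
\int_Y|w|^2\ge\eta\|w\|^2
\]
for every eigenfunction $w$ whose spectrum lies in an affine hyperplane. We claim that $\mathfrak m(U)\ge\eta$. Choose a smooth $\chi$ with $\one_Y\le\chi\le\one_U$. For fixed $D$ and large $j$, every $D$-cluster of $u_j$ lies in a hyperplane, by Lemma~\ref{lem:cluster}. The claim follows from \eqref{eq:split} by letting first $j$ and then $D$ tend to infinity.

(i) When $d=3$, the spectrum of $w$ lies on a circle, so $R\le2$. Choose $Y$ with $|Y|\ge|U|/2$. By Theorem~\ref{thm:main}, we may take $\eta=e^{-C\Theta(|U|)}$. The case of a Borel set follows from the outer regularity of $\mathfrak m$.

(ii) Take $U=B_r$ and $Y=\overline{B_{r/2}}$. If $\mathbf n$ is a unit normal to the hyperplane, then $|w|$ is invariant under translations along $\mathbf n$. The tube $E=[0,1]\mathbf n+B_{r/4}$ has measure $\gtrsim_d r^{d-1}$, and it is covered by $O(1/r)$ translates of $Y$ along $\mathbf n$. By Theorem~\ref{thm:high},
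\[
\int_Y|w|^2\gtrsim r\int_E|w|^2\ge\exp\bigl(-C_dr^{1-d}\log(1/r)\bigr)\|w\|^2 .\qedhere
\]
\end{proof}

\appendix

\section{Clusters of integer points}

The following lemma is known. It is due to Connes \cite{Connes} for spheres, and to Granville and Spencer for paraboloids; see \cite{Bou98}. We include a proof for completeness.

\begin{lem}\label{lem:cluster}
Let $D\ge2$. Every $D$-cluster in a subset of $\mathcal P_d$, or of $\{k\in\Z^d:|k|=\lambda\}$, has at most $D^{C_d}$ points. In the second case, if $\lambda>D^{C_d}$, every $D$-cluster lies in an affine hyperplane.
\end{lem}

\begin{proof}
Let $w_1,\dots,w_m\in\Z^d$ be linearly independent, and let $P$ be the orthogonal projection onto their span. Their Gram determinant is at least one. So by Cramer's rule, for $H\ge1$,
\begin{equation}\label{eq:cramer}
|w_i|\le H\ \text{ and }\ |k\cdot w_i|\le H^2\ \text{ for all }i\quad\Longrightarrow\quad|Pk|\le C_dH^{2d+1}.
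\end{equation}

Call a sequence of distinct points $k_j\in\Z^d$ a chain if $|k_{j+1}-k_j|\le D$ and $\bigl||k_{j+1}|^2-|k_j|^2\bigr|\le D$ for all $j$. We show by induction on $m$ that a chain whose affine span has dimension at most $m$ has at most $D^{C_{d,m}}$ points. This is clear for $m=0$.

Let $N$ be the bound for $m-1$. Consider a chain with more than $N$ points whose differences span a space $V$ of dimension $m$. The differences of any $N+1$ consecutive points also span $V$. Hence, for each $j$, the space $V$ has a basis of vectors $w=k_i-k_j$ with $|i-j|\le N$. These satisfy $|w|\le ND$ and
\[
|2k_j\cdot w|=\bigl||k_i|^2-|k_j|^2-|w|^2\bigr|\le2(ND)^2 .
\]
By \eqref{eq:cramer}, the projection of every $k_j$ onto $V$ has norm at most $C_d(ND)^{2d+1}$. All the $k_j$ lie in one coset of $V$, so the diameter of the chain is at most twice this number. This bounds the number of its points and completes the induction.

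A path without repetition in a $D$-cluster gives a chain. So the cluster has diameter at most $D^{C_d}$, and the bound on its cardinality follows. Finally, suppose that a cluster on the sphere lies in no hyperplane, and let $k$ be one of its points. There are $d$ independent differences $w=k'-k$ within the cluster, and they satisfy $2k\cdot w=-|w|^2$. Then \eqref{eq:cramer} gives $\lambda=|k|\le D^{C_d}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bou98} J. Bourgain, \emph{Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schrödinger equations}, Ann. of Math. 148 (1998), 363--439.

\bibitem{BR} J. Bourgain and Z. Rudnick, \emph{On the nodal sets of toral eigenfunctions}, Invent. Math. 185 (2011), 199--237.

\bibitem{BGSZ} N. Burq, P. Germain, M. Sorella and H. Zhu, \emph{Trace and observability inequalities for Laplace eigenfunctions on the torus}, arXiv:2507.16599.

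\bibitem{BZh} N. Burq and H. Zhu, \emph{Observability of Schrödinger propagators on tori in rough settings}, arXiv:2509.23965.

\bibitem{BZw} N. Burq and M. Zworski, \emph{Rough controls for Schrödinger operators on 2-tori}, Ann. H. Lebesgue 2 (2019), 331--347.

\bibitem{Connes} B. Connes, \emph{Sur les coefficients des séries trigonométriques convergentes sphériquement}, C. R. Acad. Sci. Paris Sér. A 283 (1976), 159--161.

\bibitem{FM} N. Fontes-Merz, \emph{A multidimensional version of Turán's lemma}, J. Approx. Theory 140 (2006), 27--30.

\bibitem{GMZ} P. Germain, I. Moyano and H. Zhu, \emph{On the vanishing of eigenfunctions of the Laplacian on tori}, arXiv:2406.19925.

\bibitem{Hor} L. Hörmander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{LY} K. Le Balc'h and J. Yu, \emph{Quantitative observability of the Schrödinger equation in the torus from open sets}, arXiv:2605.02480.

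\bibitem{LN} R. Lidl and H. Niederreiter, \emph{Finite fields}, 2nd ed., Cambridge University Press, 1997.

\bibitem{Lions} J.-L. Lions, \emph{Exact controllability, stabilization and perturbations for distributed systems}, SIAM Rev. 30 (1988), 1--68.

\bibitem{LM} A. Logunov and E. Malinnikova, \emph{Quantitative propagation of smallness for solutions of elliptic equations}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem{Mahler} K. Mahler, \emph{On some inequalities for polynomials in several variables}, J. London Math. Soc. 37 (1962), 341--344.

\bibitem{Nazarov} F. L. Nazarov, \emph{Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type}, St. Petersburg Math. J. 5 (1994), 663--717.

\bibitem{PR} M. Passare and H. Rullgård, \emph{Amoebas, Monge--Ampère measures, and triangulations of the Newton polytope}, Duke Math. J. 121 (2004), 481--507.

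\bibitem{Zyg72} A. Zygmund, \emph{A Cantor--Lebesgue theorem for double trigonometric series}, Studia Math. 43 (1972), 173--178.

\bibitem{Zyg74} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974), 189--201.

\end{thebibliography}

\end{document}
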